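\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CA}{\mathcal A}
\newcommand{\tA}{\tilde{\mathcal A}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\epsilon}
\newcommand{\nat}{\natural}
\newcommand{\pt}{\mathit{pt}}
\newcommand{\Ho}{\operatorname{H}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\HQ}{\operatorname{HQ}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\codim}{\operatorname{codim}}

\begin{document}

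\title[Hyperbolic Orbits on Monotone Manifolds]{Hyperbolic Orbits and
Periodic Points of Hamiltonian Diffeomorphisms of Monotone Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Ginzburg and G\"urel proved that a hyperbolic periodic orbit forces a
Hamiltonian diffeomorphism of a closed monotone symplectic manifold to have
infinitely many periodic orbits, provided that the minimal Chern number is
large and the quantum product satisfies a certain relation. We remove the
first requirement and weaken the second, thereby covering all complex
Grassmannians and full flag manifolds. We also prove the result for all del
Pezzo surfaces. On an arbitrary closed monotone manifold, we prove it when
the diffeomorphism has a non-resonant elliptic orbit, and when all its
periodic orbits are hyperbolic. The last case gives the $C^\infty$-generic
Conley conjecture for all monotone manifolds.

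The main tool is a filtered Cartan relation for the equivariant
pair-of-pants product.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
We give four conditions under which a hyperbolic periodic orbit forces a
Hamiltonian diffeomorphism of a closed monotone symplectic manifold to have
infinitely many periodic orbits. Two of them are conditions on the manifold.
The other two are conditions on the diffeomorphism and apply to every closed
monotone manifold.

On many manifolds, every Hamiltonian diffeomorphism has infinitely many
periodic orbits. This is the Conley conjecture; see \cite{GG:revisited}. It
fails for manifolds with a Hamiltonian torus action with isolated fixed
points, and there one asks which orbits force infinitely many others.
Ginzburg and G\"urel \cite{GG:hyp} showed that a contractible hyperbolic orbit
does so on a strictly monotone manifold $M^{2n}$ with minimal Chern number
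$N$, provided that $N\geq n/2+1$ and
\begin{equation}
\label{eq:GG}
\alpha'*\alpha=q^\nu[M],\quad\text{where $\nu=1$ or $|\alpha|\geq 3n+1-2N$,}
\end{equation}
for some $\alpha,\alpha'\in\Ho_{<2n}(M;\F_2)$. They suggested that the
restriction on $N$ should be unnecessary. Their theorem has since been
extended to symplectomorphisms \cite{Bat} and, for $\CP^n$, to locally maximal
orbits with non-zero local Floer homology \cite{GG:PR,Al}.

In a related direction, Shelukhin \cite{Sh:HZ} proved the Hofer--Zehnder
conjecture for monotone manifolds with semisimple quantum homology; see
\cite{AL,BX} for extensions. By this theorem, a map with finitely many periodic
points has the minimal possible number of them, counted homologically. This
excludes hyperbolic orbits when $\HQ_n(M)=0$, for instance when $n$ is odd,
but in general one of these few points could still be hyperbolic.

It has not even been known whether all periodic orbits of such a map can be
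hyperbolic. This is the obstacle to the generic Conley conjecture. The
possibility is ruled out in \cite{GG:generic,Su} unless $N=1$, $n$ is even and
the odd homology vanishes. Bai, Shelukhin, Wilkins and Xu \cite{BSWX} rule it
out when a suitable quantum Steenrod power is undeformed.

\subsection{Main theorem}
Let $M^{2n}$, $n\geq1$, be closed, connected and \emph{strictly monotone}:
$[\omega]=\lambda c_1(TM)\neq0$ on $\pi_2(M)$ with $\lambda>0$. Its quantum
homology over a field $\F$ is $\HQ_*(M)=\Ho_*(M;\F)[q,q^{-1}]$, where
$|q|=-2N$. Set $\fa=\Ho_{<2n}(M;\F)$, and let $\fa*\fa$ be the $\F$-linear span
of the quantum products of two elements of $\fa$. Let $I\subset\HQ_*(M)$ be the
ideal, possibly zero, generated by the groups $\Ho_j(M;\F)$ with
$3n+1-2N\leq j<2n$.

We call a periodic orbit \emph{non-resonant elliptic} if its linearized return
map is symplectically conjugate to a direct sum of rotations of the plane by
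angles $2\pi\theta_1,\ldots,2\pi\theta_n$ such that
\begin{equation}
\label{eq:nonres}
m_1\theta_1+\cdots+m_n\theta_n\notin\Z
\quad\text{for all integers $m_j\geq0$, not all zero.}
\end{equation}
Resonances with coefficients of both signs are allowed.

\begin{Theorem}
\label{thm:main}
Let $\varphi$ be a Hamiltonian diffeomorphism of a closed, connected, strictly
monotone manifold $M$ with a contractible hyperbolic periodic orbit. Assume
that one of the following conditions holds:
\begin{itemize}
\item[(i)] $q[M]\in\fa*\fa+I$ over $\F=\F_p$ for some prime $p$;
\item[(ii)] $M$ is a del Pezzo surface, i.e., $\dim M=4$ and
$[\omega]=\lambda c_1(TM)$ in $\Ho^2(M;\R)$;
\item[(iii)] $\varphi$ has a contractible non-resonant elliptic periodic orbit;
\item[(iv)] all contractible periodic orbits of $\varphi$ are hyperbolic.
\end{itemize}
Then $\varphi$ has infinitely many periodic orbits.
\end{Theorem}

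Case (i) contains the main theorem of \cite{GG:hyp}. Indeed, the first
alternative in \eqref{eq:GG} gives $q[M]\in\fa*\fa$, and the second gives
$I=\HQ_*(M)$.

\begin{Example}
We have $q[M]\in\fa*\fa$ for every complex Grassmannian $\Gr(k,N)$, since the
top Chern classes of the tautological and quotient bundles multiply to
$\pm q$. Up to duality, the inequality $N\geq n/2+1$ allows only $k\leq2$,
$\Gr(3,6)$ and $\Gr(3,7)$. For large $p$, the same inclusion holds for every
monotone full flag manifold $G/B$, by the quadratic Toda relation \cite{Ki}.
By the K\"unneth formula, it passes from $M$ to $M\times P$ when $P$ is
symplectically aspherical, or is monotone with the same $\lambda$ and minimal
Chern number divisible by $N$. The dimension of $P$ is arbitrary. On the other
hand, the eight del Pezzo surfaces with $N=1$ do not satisfy (i).
\end{Example}

By the Birkhoff--Lewis--Moser theorem \cite{Mo}, a $C^\infty$-generic
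Hamiltonian diffeomorphism either has infinitely many periodic orbits or has
only hyperbolic ones; see \cite{GG:generic,Su}. Since a contractible orbit
always exists, Case (iv) yields the generic Conley conjecture in the monotone
setting.

\begin{Corollary}
On every closed strictly monotone symplectic manifold, the Hamiltonian
diffeomorphisms with infinitely many periodic orbits form a
$C^\infty$-residual set.
\end{Corollary}

The proof of Case (iii) also gives a form of the Hofer--Zehnder conjecture
with no assumption on the quantum product.

\begin{Theorem}
\label{thm:HZ}
Let $\varphi$ be a Hamiltonian diffeomorphism of a closed, connected, strictly
monotone manifold $M$. Assume that $\varphi$ has finitely many periodic orbits,
one of which is contractible and non-resonant elliptic. Then, for all
sufficiently divisible $k$, the dimensions over $\F_2$ of the local Floer
homology groups of the contractible fixed points of $\varphi^k$ add up to
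$\dim\Ho_*(M;\F_2)$.
\end{Theorem}

\subsection{Discussion}
One expects Theorem \ref{thm:main} to hold without any of the conditions
(i)--(iv), and we do not prove this. A counterexample would have to have
contractible non-hyperbolic orbits, none of them non-resonant elliptic. Nor do
we show that periodic orbits accumulate on the hyperbolic orbit.

Two results from the literature are essential to the proofs. One is the
crossing energy theorem of \cite{GG:hyp}. The other is the equivariant
pair-of-pants isomorphism of Seidel \cite{Se}, Shelukhin--Zhao \cite{SZ} and
Shelukhin \cite{Sh:HZ}. The proof of Case (i) is a refinement of the argument
in \cite{GG:hyp}. Our Cartan relation is a filtered Floer-theoretic analogue
of the one found by Seidel and Wilkins \cite{SW}. The use of zero-energy
products at an elliptic orbit, under a condition close to \eqref{eq:nonres},
comes from \cite{CGG:curves}. The grading of the local equivariant product was
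exploited in \cite{CGG:St,Sh:St} and, for hyperbolic orbits, in \cite{BSWX}.

The main new points are the following. In Section \ref{sec:elliptic}, a rank
argument shows that a single elliptic orbit makes the filtered Floer complexes
of certain iterates close to that of the identity. In Section
\ref{sec:balanced}, we use the equivariant products for all primes together,
along with Minkowski's theorem on discriminants.

\section{Preliminaries}
\label{sec:prelim}

This section fixes notation and describes the algebra formed by the Floer
complexes of all iterates of $\varphi$.

\subsection{Conventions and notation}
Our sign conventions are those of \cite{GG:hyp}. The Conley--Zehnder index
$\mu$ equals $n$ at a non-degenerate maximum with small Hessian. Recapping by
$q$ lowers the action by $\lambda_0=\lambda N$, and lowers $\mu$ and the mean
index $\Delta$ by $2N$. We grade Floer complexes by $\deg=n-\mu$. This degree
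is additive under products and corresponds to codimension in $\Ho_*(M)$.

Let $\Lambda_0$ be the ring of series $\sum c_iT^{w_i}$ with $c_i\in\F$ and
$0\leq w_i\to\infty$. It is a valuation ring; we denote the valuation by
$\val$, the maximal ideal by $\Lambda_+$ and the field of fractions by
$\Lambda$. Matrices over $\Lambda_0$ have a Smith normal form. Consequently, a
finitely generated subquotient of a module with $s$ generators can be
generated by $s$ elements.

For a map $L$ of free modules of finite rank, let $v_j(L)$ be the least
valuation of a $j\times j$ minor of $L$. Thus $v_0=0$, and $v_j=\infty$ when
$j$ exceeds the rank. The number $v_j(L)$ is the sum of the $j$ smallest
exponents in the Smith normal form. It does not decrease when $L$ is composed
with another map, and $\min\{v_j(L),E\}$ depends only on $L$ modulo $T^E$.

\subsection{Floer complexes of the iterates}
\label{sec:complexes}
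\emph{From now on, $\varphi=\varphi_H$ has finitely many periodic points.}
Passing to an iterate does not affect the hypotheses of our theorems, so we
may assume that
\begin{itemize}
\item every periodic point is fixed;
\item a one-periodic orbit with a contractible iterate is contractible;
\item no Floquet multiplier other than $1$ is a root of unity;
\item contractible hyperbolic orbits have even index.
\end{itemize}
Let $z$ range over the contractible one-periodic orbits. Fix a capping of each,
and let $\CA(z)$ and $\Delta(z)$ be its action and mean index. For $k\neq0$,
the Hamiltonian $H^{\nat k}_t=kH_{kt}$ generates $\varphi^k$. Its contractible
one-periodic orbits are the iterates $z^k$. With the iterated cappings, they
have action $k\CA(z)$ and mean index $k\Delta(z)$.

The local Floer homology $\HF(z^k)$ is supported in the range
\begin{equation}
\label{eq:support}
|\mu-k\Delta(z)|\leq n,
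\end{equation}
and $\mu=k\Delta(z)$ when $z$ is hyperbolic. The group $\HF(z^{-k})$ is dual to
$\HF(z^k)$, with $\mu$ replaced by $-\mu$. By \cite{GG:gap} (see also
\cite{Sh:HZ}) and our assumption on the multipliers, $\dim\HF(z^k)$ is
independent of $k\neq0$. Set $r=\sum_z\dim\HF(z^k)$.

We use the canonical complexes of \cite{Sh:HZ}. Take a small non-degenerate
perturbation of $H^{\nat k}$, leaving it unchanged near its non-degenerate
orbits. Count each Floer trajectory with the factor $T^w$, where the
\emph{weight} $w$ is the difference of the actions of the nearby capped orbits
of $H^{\nat k}$ itself. The possible weights form a discrete set and are close
to the energies. Hence, for a small perturbation, all weights are
non-negative, and a trajectory of weight zero stays near a single orbit $z^k$.
Cancelling the local differentials by homological perturbation gives a
homotopy equivalent complex
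$$
C_k=\bigoplus_z\HF(z^k)\otimes\Lambda_0,\qquad d\equiv0\pmod{\Lambda_+},
$$
of rank $r$. Up to isomorphism, it is independent of the perturbation. We also
set $C_0=\Ho_*(M;\F)\otimes\Lambda_0$, with $d=0$.

All other operations are weighted and transferred to the complexes $C_k$ in
the same way, and they are homogeneous. Namely, suppose that $T^w$ occurs in
the matrix entry from $\xi\in\HF(z^k)$ to $\xi'\in\HF(z'^k)$ of an operation of
degree $e$. Then, for some $j\in\Z$,
\begin{equation}
\label{eq:hom}
w=k\CA(z)-k\CA(z')+j\lambda_0\quad\text{and}\quad\deg\xi'+2Nj=\deg\xi+e.
\end{equation}

For $k\neq0$, the torsion of $\Ho(C_k)$ is a sum of $(r-\dim\Ho_*(M))/2$ modules
$\Lambda_0/T^{\beta_i}$ with $\beta_i>0$. The numbers $\beta_i$ are the lengths
of the finite bars. Let $\beta(k)$ be the smallest of them, or $\infty$ if there
are none. Thus $d\equiv0\pmod{T^E}$ on $C_k$ exactly when $\beta(k)\geq E$. By
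Poincar\'e duality, $\beta(-k)=\beta(k)$.

In Section \ref{sec:dP}, we also use coefficients twisted by a character
$\tau\colon\Ho_2(M;\Z)\to\F^\times$; cf.\ \cite{Us}. Each curve is then counted
with the additional factor $\tau(A)$, where $A$ is the class obtained by
closing it up with the chosen cappings. This changes neither the moduli spaces
nor the local homology, and Sections \ref{sec:prelim} and \ref{sec:equiv} apply
without modification.

\subsection{Products}
\label{sec:products}
Let $S$ be a punctured sphere with one output, and let $f\colon S\to S^1$ be a
map equal to $k_it$ on the $i$th cylindrical end. The pull-back of $H_t\,dt$ by
$f$ is a flat Hamiltonian connection over $S$. The energy of a solution is
then equal to the action difference, so the associated operation is defined
over $\Lambda_0$. For the standard pair of pants, we obtain the usual products
$$
C_k\otimes C_l\to C_{k+l},\qquad k,l\in\Z;
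$$
see \cite{PSS,MS,Us}. They are associative and unital up to homotopy. Thus,
for every $E>0$,
$$
R^E=\bigoplus_{k\in\Z}\Ho(C_k/T^E)
$$
is an associative algebra with unit $[M]$. Its $k$th summand is $C_k/T^E$ when
$k=0$ or $\beta(k)\geq E$. We write $L_a$ for left multiplication by $a$.

On $C_0$, the product is the quantum product with $q=T^{\lambda_0}$. In
particular, $C_0/T^{\lambda_0}$ carries the classical intersection product. The
action of $C_0$ on $C_k$ is the cap product. The PSS maps identify each
$\Ho(C_k\otimes\Lambda)$ with $C_0\otimes\Lambda$, compatibly with products.
Rescaling the classes corresponding to $[M]$, we find $\kappa>0$ and cycles
$f_{\pm1}\in C_{\pm1}$ such that
\begin{equation}
\label{eq:cont}
f_1f_{-1}=f_{-1}f_1=T^\kappa[M].
\end{equation}

The time shift by $1/k$ induces an automorphism of $C_k$, whose powers we call
\emph{rotations}. On $C_0$, the only rotation is the identity. A rotation
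preserves each summand $\HF(z^k)$ modulo $\Lambda_+$. It is a continuation map,
and so acts trivially on $\Ho(C_k\otimes\Lambda)$. Since $S$ has genus zero, the
map $\Ho^0(\partial S)\to\Ho^1(S,\partial S)$ is onto. Hence the numbers $k_i$
determine the homotopy class of $f$ relative to the ends up to such time
shifts. Therefore, \emph{the operation defined by any pair $(S,f)$ is homotopic
to an iterated product, up to rotations of the inputs and the output.}

\begin{Lemma}
\label{lem:lip}
For non-zero $k$ and $l$, we have $\beta(l)\geq\beta(k)-\kappa|k-l|$.
\end{Lemma}

\begin{proof}
Let $V_k$ be the torsion of $\Ho(C_k)$, and let $s$ be the number of finite
bars, which is independent of $k$. Set $e=\kappa|k-l|$. By \eqref{eq:cont},
multiplication by $T^e$ on $V_k$ factors through $V_l$. So $T^{t+e}V_k$ is a
subquotient of $T^tV_l$ for $t\geq0$. If $t+e<\beta(k)$, the former module
requires $s$ generators. Then so does the latter, and hence $t<\beta(l)$.
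\end{proof}

\subsection{Hyperbolic and elliptic fixed points}
For a non-degenerate orbit $z$, we denote the generator of $\HF(z^k)$ by $z^k$
and the corresponding coordinate by $\sigma_z\colon C_k\to\Lambda_0$.

\begin{Lemma}
\label{lem:gap}
Let $x$ be a contractible hyperbolic orbit. There is $c\in(0,\lambda_0]$ such
that, for all $k\neq0$, $\alpha\in\fa$ and $\xi\in C_k$,
$$
x^k\alpha\equiv0\quad\text{and}\quad\sigma_x(\xi\alpha)\equiv0\pmod{T^c}.
$$
\end{Lemma}

\begin{proof}
We apply the crossing energy theorem \cite[Theorem 3.1]{GG:hyp} to $\varphi$
and $\varphi^{-1}$. It gives $c_\infty>0$, independent of $k$, such that every
non-constant Floer trajectory asymptotic to $x^k$ at either end has energy
greater than $c_\infty$. This holds for any Hamiltonian equal to $H^{\nat k}$ on
a fixed neighborhood of $x$, and any almost complex structure close to the
iterate of a fixed one.

Set $c=\min\{c_\infty/2,\lambda_0\}$. Modulo $T^c$, the orbit $x^k$ spans a direct
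summand of the perturbed complex, and this summand is untouched by the passage
to $C_k$. Represent $\alpha$ by a cycle avoiding $x(0)$. Then the constant
trajectory does not contribute to the cap product, and the lemma follows.
\end{proof}

Next, let $y$ be a contractible non-resonant elliptic orbit. Replacing all
$\theta_j$ by $-\theta_j$ if necessary, we have
\begin{equation}
\label{eq:index}
\mu(y^k)=2sk+\sum_j\big(2\lfloor k\theta_j\rfloor+1\big)
\end{equation}
for some $s\in\Z$ and all $k\neq0$. Call $k\in\Z$ \emph{$\eps$-positive} if the
fractional part of every $k\theta_j$ lies in $(0,\eps)$. Such an integer is
non-zero but may have either sign.

\begin{Lemma}[cf.\ \cite{CGG:curves}]
\label{lem:ell}
For every $\eps>0$, the $\eps$-positive integers form a subset of $\Z$ with
bounded gaps. If $k$ is $\eps$-positive, $l$ is $\eps'$-positive and
$\eps+\eps'\leq1$, then $k+l$ is $(\eps+\eps')$-positive and
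$$
\sigma_y(ab)\equiv\pm\sigma_y(a)\sigma_y(b)\pmod{\Lambda_+}
\quad\text{for all $a\in C_k$ and $b\in C_l$.}
$$
\end{Lemma}

\begin{proof}
Let $\Gamma\subset\R^n/\Z^n$ be the closed subgroup generated by
$\theta=(\theta_1,\ldots,\theta_n)$. Its Lie algebra is the annihilator of the
lattice $\{m\in\Z^n\mid m\cdot\theta\in\Z\}$. By \eqref{eq:nonres}, the span of
this lattice contains no non-zero vector with non-negative coordinates. By the
separation theorem, the Lie algebra then contains a vector with positive
coordinates. So $\Gamma\cap(0,\eps)^n$ is a non-empty open subset of $\Gamma$.
Translation by $\theta$ is minimal on $\Gamma$, which gives the first assertion.

Modulo $\Lambda_+$, the coefficient of $y^{k+l}$ in a product counts solutions
that stay near $y$. There the connection is flat, so the only such solution is
the constant one. Its index $\mu(y^k)+\mu(y^l)-n-\mu(y^{k+l})$ vanishes by
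\eqref{eq:index}. As in \cite{Se,CGG:curves}, the linearized operator is
injective: an element of its kernel is parallel by the energy identity, and it
decays at the punctures. This argument does not depend on the signs of $k$ and
$l$. Hence the constant solution is regular and contributes $\pm1$.
\end{proof}

\section{Equivariant products}
\label{sec:equiv}

In this section we compare multiplication on $C_m$ with multiplication on
$C_{pm}$. This is the technical result on which all four cases rest.

\subsection{Setting}
Let $\F$ be a perfect field of characteristic $p$. Let $u$ be a variable of
degree $1$ if $p=2$, and of degree $2$ otherwise. Denote by $\hat\Lambda_0$ the
ring defined like $\Lambda_0$, but over the field $\F(u)$. It contains
$\Lambda_0[u]$. The valuation of an element of $\Lambda_0[u]$ does not decrease
when we set $u=0$.

\begin{Theorem}
\label{thm:equiv}
Let $m\neq0$.
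\begin{itemize}
\item[(a)] We have $\beta(pm)\geq p\beta(m)$.
\end{itemize}
Assume further that $p=2$ or that all $C_k$ are concentrated in even degrees.
Let $E$ be a real number with $0<E\leq\beta(m)$.
\begin{itemize}
\item[(b)] There is an additive map $P\colon C_m\to C_{pm}[u]/T^E$ with
$P(c\xi)=c^pP(\xi)$ for $c\in\Lambda_0$. Modulo $\Lambda_+$, it is a direct sum of
maps $\HF(z^m)\to\HF(z^{pm})[u]$ which multiply degrees by $p$ and send bases
over $\F$ to bases over $\F(u)$. At $u=0$, the element $P(\xi)$ equals $\xi^p$, up
to rotations of the factors and of the product.

\item[(c)] Let $a\in C_k$ be a cycle modulo $T^E$, where $m+k\neq0$ and
$\beta(m+k)\geq E$. There is a $\Lambda_0[u]$-linear map
$Q_a\colon C_{pm}[u]/T^E\to C_{p(m+k)}[u]/T^E$ satisfying the Cartan relation
$$
Q_a(P(\xi))=P(a\xi)\quad\text{for all $\xi\in C_m$.}
$$
At $u=0$, the map $Q_a$ equals $L_{a'}$ up to rotations of its source and
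target, where $a'\in C_{pk}$ is a product of $p$ rotations of $a$.
\end{itemize}
\end{Theorem}

Parts (a) and (b) are essentially contained in \cite{Se,SZ,Sh:HZ}; see also
\cite{CGG:HZ} for (a). By (b), the matrices of the maps $P$ are invertible over
$\hat\Lambda_0$. So the Cartan relation can be written as
\begin{equation}
\label{eq:conj}
Q_a\equiv P\,L_a^{(p)}\,P^{-1}\pmod{T^E},
\end{equation}
where $L_a^{(p)}$ is the matrix of $L_a\colon C_m\to C_{m+k}$ with every entry
raised to the power $p$. Taking minors and then setting $u=0$, we obtain
\begin{equation}
\label{eq:minors}
v_j\big(L_{a'}\colon C_{pm}\to C_{p(m+k)}\big)\geq
\min\big\{p\,v_j(L_a\colon C_m\to C_{m+k}),\,E\big\}.
\end{equation}

\begin{Corollary}
\label{cor:thick}
For every $E$, any subset of $\Z$ with bounded gaps contains arbitrarily large
$k$ with $\beta(k)\geq E$.
\end{Corollary}

\begin{proof}
By (a), $\beta(p^s)\geq p^s\beta(1)$, and $\beta(1)>0$. By Lemma \ref{lem:lip},
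we have $\beta\geq E$ on an interval around $p^s$ whose length tends to infinity
with $s$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:equiv}}
Let $G=\Z/p$. We perturb $H^{\nat m}$ so that its $p$th iterate is
non-degenerate, and use this iterate as the perturbation of $H^{\nat pm}$. The
$G$-equivariant Floer complex of \cite{Se,SZ,Sh:HZ} counts pairs consisting of
a Morse trajectory in $EG=S^\infty$ and a Floer cylinder, whose auxiliary data
depend equivariantly on that trajectory. After homological perturbation, this
complex is $C_{pm}\otimes\Ho^*(BG;\F)$, and the lowest order term of its
differential is $d$. Here $\Ho^*(BG;\F)$ is $\F[u]$ if $p=2$. For odd $p$, it is a
free $\F[u]$-module on two generators, of degrees $0$ and $1$.

All matrix entries of equivariant operations are polynomials in $u$. Indeed,
by homogeneity, the weight in a given entry decreases linearly with the power
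of $u$, and weights are non-negative. In particular, only a compact part of
$EG$ is relevant to each operation. Extending scalars to $\hat\Lambda_0$ gives
the Tate complex.

\smallskip
\emph{Parts (a) and (b).} Consider the $p$-fold cyclic cover of the cylinder
branched over one interior point and over the output end. It defines the
equivariant pair-of-pants product, a chain map from the equivariant complex of
$C_m^{\otimes p}$ to $C_{pm}\otimes\Ho^*(BG;\F)$. We quote two facts from
\cite{Se,SZ,Sh:HZ}.
\begin{itemize}
\item Modulo $\Lambda_+$, this map is the sum of the local products at the
orbits $z^m$, and each of these is an isomorphism on Tate homology.
\item The finite bars of the Tate complex of $C_m^{\otimes p}$ have lengths
$p\beta_i$, where $\beta_i$ are the lengths for $C_m$. Each occurs twice when $p$
is odd.
\end{itemize}
Every orbit of $H^{\nat pm}$ is an iterate of an orbit of $H^{\nat m}$. By the
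first fact and Nakayama's lemma, the product is therefore a homotopy
equivalence of Tate complexes over $\hat\Lambda_0$. The target has rank $r$ if
$p=2$, and $2r$ otherwise. So the infinite bars and the bars in the second
fact account for all of its rank. Hence the equivariant differential is
divisible by $T^{p\beta(m)}$. The same is then true of $d$, which proves (a).

Now work modulo $T^E$. The differentials of $C_m$ and of
$C_{pm}\otimes\Ho^*(BG;\F)$ vanish. For $\xi\in C_m$, the element $\xi^{\otimes p}$
is a $G$-invariant cycle, and we let $P(\xi)$ be its image under the product.
For odd $p$, this image lies in the even part $C_{pm}[u]/T^E$. The difference
$(\xi+\xi')^{\otimes p}-\xi^{\otimes p}-\xi'^{\otimes p}$ is a sum of free
$G$-orbits, so its class is killed by $u$. As the target has no $u$-torsion,
$P$ is additive.

Modulo $\Lambda_+$, the $p$th tensor powers of a basis form a basis of the Tate
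homology of $C_m^{\otimes p}$, or of its even part when $p$ is odd. The claim
about bases thus follows from the first fact. The claim about degrees is the
index formula. Finally, the term of order zero in $u$ is the non-equivariant
operation defined by the same surface, and this is described in Section
\ref{sec:products}.

\smallskip
\emph{Part (c).} Let $S$ be the pair of pants defining
$C_k\otimes C_m\to C_{m+k}$. Let $\tilde S$ be its $p$-fold cyclic cover branched
over the second input and the output, with the pulled-back connection. Thus
$\tilde S$ is a cylinder with $p$ additional inputs, which $G$ permutes freely.
When $k=0$, these inputs are marked points with incidence conditions.

Apply the Borel construction to $\tilde S$, exactly as for an equivariant
continuation map. On the two ends of the cylinder, the data are those of the
equivariant complexes. On the additional ends, they are those of $C_k$,
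independent of the parameter in $S^\infty$. We choose the data invariant under
the shift of $S^\infty$, which makes the count linear in $u$. Since $G$ acts
freely on $S^\infty$, generic equivariant data are regular, and they can be
chosen with arbitrarily small curvature. Hence the weights are non-negative,
as in Section \ref{sec:complexes}. By monotonicity, sphere bubbles do not occur
in moduli spaces of dimension at most one. Breaking at the additional ends
gives the ordinary differential of $C_k^{\otimes p}$. Inserting the invariant
cycle $a^{\otimes p}$ there, we obtain a chain map $Q_a$ modulo $T^E$. Its value
at $u=0$ is again given by Section \ref{sec:products}.

To prove the Cartan relation, choose a path $\zeta\colon\R\to S$ running from
the second input to the output. Let $\tilde S_t$ be the $p$-fold cyclic cover of
$S$ branched over $\zeta(t)$ and the output, with the pulled-back connection.
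This is a family of $G$-surfaces, each with one output and two free orbits of
inputs. Insert $a^{\otimes p}$ and $\xi^{\otimes p}$ at these orbits.

As $t\to-\infty$, the branch point escapes through the second input, and
$\tilde S_t$ breaks into the surface defining $P$ followed by $\tilde S$. This
end of the family gives $Q_a(P(\xi))$. As $t\to\infty$, the branch point escapes
through the output, and $\tilde S_t$ breaks into $p$ copies of $S$ followed by
the surface defining $P$. This end gives $P(a\xi)$. Transversality,
compactness and the energy estimate hold for the family for the same reasons
as for $\tilde S$. So the two expressions are homologous modulo $T^E$. They are
equal, because the equivariant differential of the target vanishes modulo
$T^E$. \qed

\section{Proof of the main theorem}

\subsection{Idea of the proof}
We keep the assumption that $\varphi$ has finitely many periodic points and
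derive a contradiction in each case. Let $x$ be the hyperbolic orbit. By Lemma
\ref{lem:gap}, at low energy $x^k$ spans a direct summand of $C_k$ on which
$\fa$ acts trivially. In Case (i), this contradicts the relation in quantum
homology. In Case (iii), we show that some $C_k$ is almost a retract of $C_0$,
which has no such summand. In Case (iv), the Cartan relation forces the quantum
homology to be reduced modulo every prime, which is impossible. For a del
Pezzo surface, one of the last two arguments always applies.

\subsection{Case (i)}
Write
$$
q[M]=\sum_i\alpha_i*\alpha_i'+\sum_j\gamma_j*\gamma_j',
$$
where $\alpha_i,\alpha_i',\gamma_j\in\fa$ are homogeneous,
$\codim\gamma_j\leq2N-n-1$, and $\gamma_j'\in\HQ_*(M)$. Choose $s\geq0$ so that all
$q^s\gamma_j'$ lie in $C_0$. Fix $E>(s+1)\lambda_0$ and $0<\eps<\min\{c,\lambda/2\}$.

Consider the integers $k$ for which every $k(\CA(x)-\CA(z))$ lies within $\eps$
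of $\lambda_0\Z$. They form a set with bounded gaps. By Corollary
\ref{cor:thick}, we can take an arbitrarily large such $k$ with $\beta(k)\geq E$.
For $\alpha\in\fa$, the weights in the row and the column of $x^k$ in the matrix
of $\xi\mapsto\xi\alpha$ lie within $\eps$ of $\lambda_0\Z$, by \eqref{eq:hom}. They
are at least $c>\eps$, by Lemma \ref{lem:gap}. Hence they are at least
$\lambda_0-\eps$, and
\begin{equation}
\label{eq:two}
\val\sigma_x\big((x^k\alpha_i)\alpha_i'\big)\geq2(\lambda_0-\eps)>\lambda_0.
\end{equation}

We claim that $x^k\gamma_j\equiv0\pmod{T^E}$ when $k$ is large. Let
$\tA=\CA-\lambda\Delta/2$ be the augmented action. By \eqref{eq:support} and
\eqref{eq:hom}, a weight in the $\HF(z^k)$-component of $x^k\gamma_j$ has the form
$$
w=k\big(\tA(x)-\tA(z)\big)+\frac{\lambda}{2}(\codim\gamma_j+t),\qquad|t|\leq n.
$$
If $\tA(z)=\tA(x)$, then $w\leq\lambda_0-\lambda/2<\lambda_0-\eps$, which is
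impossible. Otherwise $|w|\geq E$ for large $k$, and the claim follows since
$w\geq0$.

Now multiply $x^k$ by $q^s$ times the relation, in the algebra $R^E$. This gives
$$
T^{(s+1)\lambda_0}\equiv T^{s\lambda_0}\sum_i\sigma_x\big((x^k\alpha_i)\alpha_i'\big)
\pmod{T^E},
$$
contradicting \eqref{eq:two}. \qed

\subsection{Case (iii) and Theorem \ref{thm:HZ}}
\label{sec:elliptic}
Consider the following recurrence property.
\begin{itemize}
\item[(R)] For every $\eta\in(0,\lambda_0)$, there exist $K\neq0$ with
$\beta(K)\geq\lambda_0$ and elements $b\in C_K$ and $b'\in C_{-K}$ such that
$bb'\equiv T^\eta[M]\pmod{T^{\lambda_0}}$.
\end{itemize}
This is an algebraic form of the recurrence in the spectral norm established
for pseudo-rotations of $\CP^n$ in \cite{GG:PR}.

\begin{Lemma}
\label{lem:R}
If \textup{(R)} holds, then $r=\dim\Ho_*(M;\F)$ and $\varphi$ has no contractible
hyperbolic orbit.
\end{Lemma}

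\begin{proof}
Since $T^\eta\xi\equiv b(b'\xi)$, multiplication by $T^\eta$ on $C_K/T^{\lambda_0}$
factors through $C_0/T^{\lambda_0}$. Its image requires $r$ generators, so
$r\leq\dim\Ho_*(M;\F)$. The opposite inequality always holds.

Suppose that $x$ is hyperbolic. Take $\eta<c$ and work modulo $T^c$. By Lemma
\ref{lem:gap}, the element $w=b'x^K\in C_0$ satisfies $w[\pt]\equiv0$. The
product on $C_0/T^c$ is classical, so the coefficient of $[M]$ in $w$ vanishes.
Thus $w\in\fa\otimes\Lambda_0/T^c$. Applying Lemma \ref{lem:gap} again, we get
$T^\eta\equiv\sigma_x(bw)\equiv0$, a contradiction.
\end{proof}

Case (iii) and Theorem \ref{thm:HZ} follow from Lemma \ref{lem:R} and the next
result.

\begin{Proposition}
\label{prop:R}
If $\varphi$ has a contractible non-resonant elliptic orbit $y$, then
\textup{(R)} holds over $\F=\F_2$.
\end{Proposition}

\begin{proof}
For $0<\eps<1/2$, call $(k,m,a)$ an \emph{$\eps$-triple} if
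\begin{itemize}
\item $k$ is $\eps$-positive;
\item $m$ and $m+k$ are non-zero, and $\beta(m),\beta(m+k)\geq1/\eps$;
\item $a\in C_k$ is a cycle modulo $T^{1/\eps}$, and $\sigma_y(a)\notin\Lambda_+$.
\end{itemize}
The set of $\eps$-triples shrinks as $\eps$ decreases, but it is never empty.
Indeed, by Lemma \ref{lem:ell} and Corollary \ref{cor:thick}, there is an
$\eps$-positive $k>0$ with $\beta(k)\geq1/\eps$. We can then take $a=y^k$ and any
$m>0$ with $\beta(m)\geq1/\eps+\kappa k$.

For a triple, write $v_j=v_j(L_a\colon C_m\to C_{m+k})$. Let $\rho$ be the largest
$j$ such that $v_j$ is bounded on the set of $\eps$-triples for some $\eps$. Since
$v_0=0$ and $v_{r+1}=\infty$, we have $0\leq\rho\leq r$.

\smallskip
\emph{Step 1: For every $\delta>0$, there is $\eps$ such that $v_\rho\leq\delta$ for
all $\eps$-triples.}

Suppose that $v_\rho\leq V$ for all $\eps_0$-triples. We may assume that
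$1/\eps_0>V$. Given an $(\eps/2)$-triple $(k,m,a)$, let $a'$ be as in Theorem
\ref{thm:equiv}(c). Rotations preserve the condition
$\sigma_y(a)\notin\Lambda_+$. So $(2k,2m,a')$ is an $\eps$-triple, by Lemma
\ref{lem:ell} and Theorem \ref{thm:equiv}(a). Starting with a
$(2^{-s}\eps_0)$-triple and doubling $s$ times, we arrive at an $\eps_0$-triple.
By \eqref{eq:minors}, the original triple satisfies
$\min\{2^sv_\rho,1/\eps_0\}\leq V$. Hence $v_\rho\leq2^{-s}V$.

\smallskip
\emph{Step 2: For all $\eps$ and $W$, there is $b\in C_K\setminus\Lambda_+C_K$ such
that $(2K,-K,b^2)$ is an $\eps$-triple and
$v_{\rho+1}(L_b\colon C_0\to C_K)\geq W$.}

Choose $g$ so that any $g+1$ consecutive integers include an
$(\eps/4)$-positive one. Take $E\geq\max\{4/\eps,\,W+(\rho+1)\kappa g\}$. By the
maximality of $\rho$, there is an $\eps'$-triple $(k,m,a)$ with
$1/\eps'\geq E+\kappa g$ and $v_{\rho+1}\geq E$. Pick $0\leq i\leq g$ such that
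$m'=m+i$ is $(\eps/4)$-positive. Then $K=k+m'$ is $(\eps/2)$-positive. By Lemma
\ref{lem:lip}, $\beta(m')\geq E$ and $\beta(K)\geq E$.

By \eqref{eq:cont}, for $\xi\in C_{m'}$ we have
$$
T^{\kappa i}a\xi=\big(a(\xi f_{-1}^i)\big)f_1^i\quad\text{in $R^E$.}
$$
Thus, modulo $T^E$, the map $T^{\kappa i}L_a\colon C_{m'}\to C_K$ factors through
$L_a\colon C_m\to C_{m+k}$. It follows that
$$
v_{\rho+1}(L_a\colon C_{m'}\to C_K)\geq E-(\rho+1)\kappa g\geq W.
$$
Set $b=ay^{m'}$. Modulo $T^E$, the map $L_b\colon C_0\to C_K$ factors through
$L_a\colon C_{m'}\to C_K$, which gives the required bound. By Lemma
\ref{lem:ell}, $2K$ is $\eps$-positive, and neither $\sigma_y(b)$ nor
$\sigma_y(b^2)$ lies in $\Lambda_+$. Since $\beta(\pm K)\geq E$, we conclude that
$(2K,-K,b^2)$ is an $\eps$-triple.

\smallskip
\emph{Step 3: Property \textup{(R)} holds.}

Given $\eta\in(0,\lambda_0)$, set $\delta=\eta/(2n+1)$. Choose $\eps\leq1/\lambda_0$ as
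in Step 1, and then $b$ as in Step 2 with $W=\lambda_0+\delta$. All congruences
below are modulo $T^{\lambda_0}$. Consider the two maps
$$
C_{-K}\xrightarrow{\ L'\ }C_0\xrightarrow{\ L\ }C_K
$$
given by left multiplication by $b$. As $LL'\equiv L_{b^2}$, we have
$$
v_\rho(L)\leq v_\rho(LL')\leq\delta\quad\text{and}\quad
v_{\rho+1}(L)\geq\lambda_0+\delta.
$$
So all but the first $\rho$ exponents in the Smith normal form of $L$ are at
least $\lambda_0$. In other words, $L\equiv\pi L$ for a projection $\pi$ of $C_K$
onto a direct summand $Z$ of rank $\rho$. The map $\pi LL'\colon C_{-K}\to Z$ has a
$\rho\times\rho$ minor of valuation at most $\delta$. Hence its image contains
$T^\delta Z$. Since $b\equiv L([M])\equiv\pi b$, there is $\xi\in C_{-K}$ with
$$
T^\delta b\equiv bw,\quad\text{where }w=b\xi\in C_0.
$$

Write $w=w_0[M]+w_+$ with $w_0\in\Lambda_0$ and $w_+\in\fa\otimes\Lambda_0$. Then
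$bw_+\equiv(T^\delta-w_0)b$. The product on $C_0/T^{\lambda_0}$ is classical, so
$w_+^{2n+1}\equiv0$. Therefore $(T^\delta-w_0)^{2n+1}b\equiv0$. Since
$b\notin\Lambda_+C_K$, we get
$$
\val(T^\delta-w_0)\geq\lambda_0/(2n+1)>\delta,
$$
and so $\val w_0=\delta$. Setting $w'=\sum_{i=0}^{2n}w_0^{2n-i}(-w_+)^i$, we obtain
$$
b(\xi w')\equiv ww'\equiv w_0^{2n+1}[M].
$$
The scalar $w_0^{2n+1}$ is a unit times $T^\eta$. Thus a unit multiple of $\xi w'$
is the required element $b'$.
\end{proof}

\subsection{Case (iv)}
\label{sec:balanced}
For $0<\eps<1/2$, call $k\neq0$ \emph{$\eps$-small} if every $k\Delta(z)$ lies
within $\eps$ of an even integer, which we denote by $[k\Delta(z)]$. Such $k$
exist for every $\eps$. For $\eps$-small $k$, define the \emph{defect} of a
homogeneous class $\xi\in\HF(z^k)$ to be
$$
\deg\xi+[k\Delta(z)].
$$
By \eqref{eq:support}, this is an integer in $[0,2n]$, of the same parity as
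$\deg\xi$. Passing from $k$ to $-k$ exchanges the defects $e$ and $2n-e$. If
$p\eps<1/2$, then $[pk\Delta(z)]=p[k\Delta(z)]$. In that case the reduction of $P$
modulo $\Lambda_+$ multiplies defects by $p$, where $u$ is assigned the defect
$\deg u$.

Call $\varphi$ \emph{balanced} if, for some $\eps$, all $\eps$-small $k$ and all
primes $p$, the groups $\HF(z^k)$ over $\F_p$ are concentrated in defect $n$. In
Case (iv), $\varphi$ is balanced because $\mu(z^k)=k\Delta(z)$ is even for all $z$
and $k$. So this case follows from the next result.

\begin{Proposition}
\label{prop:balanced}
The diffeomorphism $\varphi$ is not balanced.
\end{Proposition}

\begin{proof}
Assume that it is, and let $\F=\F_p$. For $\eps$-small $k$, all generators of
$C_k$ have the same parity. Hence $d=0$ and $r=\dim\Ho_*(M;\F_p)$. Since $[M]$ is
even, this parity is even. It follows that every $C_k$, including $C_0$, has
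zero differential and is concentrated in even degrees. As this holds for all
$p$, the group $\Ho_*(M;\Z)$ is torsion-free and concentrated in even degrees.
With the quantum product at $q=1$, it is a commutative ring $B$, free of
finite rank over $\Z$.

We claim that $B/pB$ is reduced for every $p$. The map
$\alpha\mapsto T^{-\lambda\codim(\alpha)/2}\alpha$ embeds the ring $B/pB$ into
$C_0\otimes\Lambda$. So, if the claim fails, there is a non-zero $a\in C_0$ with
$a^p=0$. Choose an $(\eps/p)$-small $m$. The map $L_a\colon C_m\to C_m$ is
non-zero, since $C_m\otimes\Lambda\cong C_0\otimes\Lambda$ as modules. Write its
matrix as $T^vX$, where the reduction $X_0$ of $X$ modulo $\Lambda_+$ is non-zero.

Apply Theorem \ref{thm:equiv} with $k=0$ and $E>pv$. All generators of $C_m$
and $C_{pm}$ have defect $n$. Therefore the matrix of $P$ reduces modulo
$\Lambda_+$ to $u^eP_0$, where $e\deg u=(p-1)n$ and $P_0$ is an invertible matrix
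over $\F_p$. The power of $u$ cancels in \eqref{eq:conj}, and the coefficient of
$T^{pv}$ in $Q_a$ is
$$
P_0X_0^{(p)}P_0^{-1}.
$$
This matrix is non-zero and independent of $u$. Hence $Q_a$ does not vanish at
$u=0$. But at $u=0$ it is $L_{a^p}=0$, up to rotations. This proves the claim.

A reduced finite algebra over $\F_p$ has a non-degenerate trace form. So the
discriminant of $B$ is divisible by no prime, and equals $\pm1$. Thus $B$ is a
product of rings of integers of number fields with discriminant $\pm1$. By
Minkowski's theorem, each of these fields is $\Q$. Hence $B$ is a product of
copies of $\Z$, and every element of $B/2B$ is idempotent. In particular,
$$
[\pt]*[\pt]=[\pt]\quad\text{in $B/2B$.}
$$
On the other hand, three-point Gromov--Witten invariants of non-zero classes
vanish when one of the insertions is $[M]$; see \cite{MS}. So the coefficient
of $[\pt]$ in $[\pt]*[\pt]$ is the intersection number $[\pt]\cdot[\pt]=0$. This
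is a contradiction.
\end{proof}

\subsection{Case (ii)}
\label{sec:dP}
By the classification of monotone four-manifolds (see \cite{OO,MS}), $M$ is
$\CP^2$, $S^2\times S^2$, or the blow-up of $\CP^2$ at one to eight points. The
first two are covered by Case (i), so we assume that $M$ is a blow-up. The
following lemma is the degeneration argument of Bayer and Manin \cite{BM,Bay},
carried out in positive characteristic.

\begin{Lemma}
\label{lem:ss}
For every prime $p$, there is a character
$\tau\colon\Ho_2(M;\Z)\to\bar\F_p^\times$ for which the twisted quantum homology
at $q=1$ is a product of copies of $\bar\F_p$.
\end{Lemma}

\begin{proof}
Let $\ell$ be the class of a line and $E_i$ the exceptional classes. Let $M'$ be
$\CP^2$ if $p\neq3$, and its blow-up at the first point if $p=3$. The untwisted
quantum homology of $M'$ at $q=1$ is $\bar\F_p[t]/(t^3-1)$ or
$\bar\F_3[t]/(t^4+t^3-1)$, respectively, and is semisimple. Let $\tau$ be trivial
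on $\Ho_2(M')$, and set $\tau(E_i)=Z_i^{-1}$ for the remaining exceptional classes.

A non-zero class contributing to the quantum product is either some $E_i$, or
has the form $e\ell-\sum m_iE_i$ with $e>0$ and all $m_i\geq0$. Classes coming
from $M'$ have the same invariants as in $M'$; see \cite{GP}. By the divisor
axiom, the class $E_i$ contributes only to $E_i*E_i$, where it gives
$Z_i^{-1}E_i$. Any other class contributing to the $E_i$-component of a product
has $m_i\geq1$, and so carries a factor $Z_i$.

It follows that $\Ho_*(M')$ and the elements $Y_i=Z_iE_i$ span a free algebra
over the polynomial ring in the variables $Z_i$. When all $Z_i$ vanish, the
$Y_i$ are orthogonal idempotents, they span an ideal, and the quotient is the
quantum homology of $M'$. Hence the discriminant of this algebra is a non-zero
polynomial. It remains to choose non-zero values of the $Z_i$ at which it does
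not vanish.
\end{proof}

Fix such twisted coefficients. Then $C_0\otimes\Lambda$ is a product of copies of
$\Lambda$, with idempotents $e_i$. By the theorem of Entov and Polterovich
\cite{EP} (see also \cite{Us,Sh:HZ}), the spectral invariants of $e_i$ for a
Hamiltonian and for its inverse have a uniformly bounded sum. Represent
suitable multiples of each $e_i$ by cycles in $C_m$ and $C_{-m}$, and sum over
$i$. We obtain a constant $D$ and, for every $m\neq0$, cycles
$g_{\pm m}\in C_{\pm m}$ with
\begin{equation}
\label{eq:uniform}
g_mg_{-m}=T^D[M].
\end{equation}

As in \cite{Sh:HZ}, this excludes finite bars. Indeed, multiplication by $T^D$
on $\Ho(C_m)$ factors through the torsion-free module $C_0$, so all finite bars
have length at most $D$. However, $\beta(p^s)\geq p^s\beta(1)$. Thus $d=0$ on every
$C_k$, and the local Floer homology over $\F_p$ vanishes in odd degrees. This
holds for all $p$, so the integral local Floer homology is torsion-free. In
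particular, the graded dimension of $\HF(z^k)$ is independent of the field.

As $n=2$, the only possible defects are $0$, $2$ and $4$. By Proposition
\ref{prop:balanced}, for every $\eps$ there is an $\eps$-small $k$ for which
defect $0$ or $4$ occurs. Replacing $k$ by $-k$ if necessary, we may assume that
defect $0$ occurs. We will deduce (R) over $\bar\F_2$ with the above twisting.
By Lemma \ref{lem:R}, this completes the proof. The orbit carrying the class of
defect $0$ may be degenerate, so we cannot simply quote Proposition
\ref{prop:R}. Instead, we adapt its proof.

Now call $(k,m,a)$ an $\eps$-triple if $k$ is $\eps$-small, $m$ and $m+k$ are
non-zero, and $a\in C_k$ reduces modulo $\Lambda_+$ to a non-zero class of defect
$0$. We have just seen that such triples exist for every $\eps$. Here
$\beta\equiv\infty$. Moreover, all rotations are trivial, because $C_k$ embeds
into $\Ho(C_k\otimes\Lambda)$.

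Let $(k,m,a)$ be an $(\eps/2)$-triple. By Theorem \ref{thm:equiv}(b), the
reduction of $P(a)$ is non-zero and has defect $0$. All classes in
$\HF(z^{2k})$ have non-negative defect and $u$ has defect $1$. So this reduction
is independent of $u$, and equals the reduction of $a^2$. Hence both
$(2k,2m,a^2)$ and $(2k,-k,a^2)$ are $\eps$-triples. In particular, if we define
$\rho$ as before, Step 1 holds with the same proof.

For Step 2, take an $(\eps/2)$-triple with $v_{\rho+1}\geq W+(\rho+1)D$. By
\eqref{eq:uniform},
$$
T^Da\xi=\big(a(\xi g_m)\big)g_{-m}\quad\text{for all $\xi\in C_0$.}
$$
Therefore $v_{\rho+1}(L_a\colon C_0\to C_k)\geq W$, and we can take $K=k$ and $b=a$.
Step 3 uses only the statements of Steps 1 and 2, so (R) holds. This finishes
Case (ii) and the proof of Theorem \ref{thm:main}. \qed

\end{document}
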